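# Ihara's lemma and an integral Jacquet–Langlands correspondence for Shimura curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Helm described the Tate modules of Jacobians of Shimura curves over $\mathbb Q$, at non-Eisenstein maximal ideals of residue characteristic $\ell>3$, as tensor products modulo torsion. He deduced an upper bound for mod $\ell$ multiplicities. We prove his description for every $\ell$, every level and every totally real field. Outside one local case at $\ell$, we show that for the full Jacobian there is no torsion to discard, and that his upper bound is an equality. No minimality or Taylor–Wiles hypothesis is needed. The main tool is a proof of Ihara's lemma for all Shimura curves, with no condition on $\ell$, the level or the residual image.

## 1. Introduction

### 1.1. Setting

Let $F$ be a totally real field with a fixed real place $\tau$. For a finite set $\Delta$ of primes of $F$, let $B_\Delta$ be the quaternion algebra that has $\Delta$ as its set of finite ramified places and is ramified at every real place other than $\tau$. Call $\Delta$ *indefinite* if $B_\Delta$ splits at $\tau$, and *definite* otherwise.

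Fix an indefinite set $\Delta_0$, a disjoint set $P$ of primes of even cardinality, and a compact open subgroup $K^P=\prod_{v\notin P}K_v$ of the adelic unit group of $B_{\Delta_0}$ away from $P$. For $D\subset P$ of even cardinality, let $X^D$ be the Shimura curve of $B_{\Delta_0\cup D}$ whose level is $K^P$ outside $P$, maximal at $D$, and Iwahori at $P\setminus D$. Let $J^D$ be the $(P\setminus D)$-new subvariety of $\operatorname{Pic}^0(X^D)$. Thus $J^P$ is a full Jacobian.

For $p\in P$, let $u_p$ be minus the Atkin–Lehner operator if $p\notin D$, and the action of a uniformizer of the local division algebra if $p\in D$. On $p$-new forms this is the usual $U_p$. Let $\mathbb T\subset\operatorname{End}(J^\emptyset)$ be a commutative ring generated by the $T_v,S_v$ for almost all $v$, by the $u_p$, and by any further double coset operators away from $P$. By Jacquet–Langlands, $\mathbb T$ acts faithfully on every $J^D$.

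The setting of Helm [He] is $F=\mathbb Q$, $\Delta_0=\emptyset$, $P=\{p\mid N\}$, level $\Gamma_H(M)$ outside $P$, and $\mathbb T$ the full Hecke algebra. His $J^1$ is our $J^\emptyset$.

Let $\mathfrak n\subset\mathbb T$ be a maximal ideal of residue characteristic $\ell$. Assume that it is *non-Eisenstein*, meaning that the associated $\bar\rho:G_F\to \mathrm{GL}_2(\mathbb T/\mathfrak n)$ is absolutely irreducible. We use the following notation.

- $T_{\mathfrak n}J=\operatorname{Hom}(J[\mathfrak n^\infty],\mu_{\ell^\infty})$, and $\mathcal X_p(J)$ is the character group of the toric reduction of $J$ at $p$.
- $V_{\mathfrak n}$ is the free $\mathbb T_{\mathfrak n}$-module of rank two with $G_F$-action satisfying $\operatorname{tr}\mathrm{Frob}_v=T_v$.
- $W_p\subset G_F$ is a Weil group at $p$, and $\deg:W_p\to\mathbb Z$ sends arithmetic Frobenius to $1$.

Put
$$L_p=V_{\mathfrak n}\Big/\sum_{g\in W_p}(g-u_p^{\deg g})V_{\mathfrak n}.$$
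Call $p$ *scalar* if $\bar\rho(W_p)$ consists of scalar matrices. In Helm's terminology, this says that $\mathfrak n$ is not controllable at $p$. Let $k(D)$ be the number of scalar primes in $D$.

### 1.2. What was known

Ribet [R3] found the first Shimura curves with multiplicity two. For $F=\mathbb Q$ and $\ell>3$, Helm proved parts (a) and (b) of Theorem 1 below [He, Theorems 6.1 and 8.5], and deduced
$$\dim J^D[\mathfrak n]\le 2^{k(D)}\dim J^\emptyset[\mathfrak n]$$
[He, Corollary 8.10]. In [He, §9] he conjectured that (a) also holds for $\ell=2,3$, at suitable levels. He also asked whether controllability is necessary for multiplicity one. Hamidi [Ha] recently extended the upper bound to $\ell=3$, and to full Jacobians, at squarefree $\Gamma_0$-level.

Manning [Ma, Theorem 1.1] proved by patching that the multiplicity is exactly $2^k$ at *minimal* level, over totally real fields. His hypotheses include the following:

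- $\ell$ is odd, unramified in $F$ and prime to the discriminant;
- $\bar\rho$ is finite flat at $\ell$, and $\bar\rho|_{G_{F(\zeta_\ell)}}$ is absolutely irreducible;
- $\mathrm Np\not\equiv-1 \pmod \ell$ at the primes of the discriminant.

Earlier exact results of Cheng and Fu require $\bar\rho$ to ramify at sufficiently many primes of the discriminant; see [Ma, §1.2].

Ihara's lemma for Shimura curves was proved by Diamond and Taylor [DT] for $F=\mathbb Q$, under restrictions that include $\ell$ being prime to the level and the discriminant. Manning and Shotton [MS] proved it for totally real $F$ when $\ell>2$ and the image of $\bar\rho$ contains a conjugate of $\mathrm{SL}_2(\mathbb F_\ell)$, with a further condition if $\ell=5$.

### 1.3. Results

All tensor products in this paper are ordinary ones. Unlike in [He], torsion is not divided out.

**Theorem 1.** *Let $F$, $K^P$ and $\ell$ be arbitrary, and let $\mathfrak n$ be non-Eisenstein.*

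*(a) For each $p\in P$, the natural map*
$$\operatorname{Hom}_{\mathbb T_{\mathfrak n}[G_F]}(V_{\mathfrak n},T_{\mathfrak n}J^P)\longrightarrow\operatorname{Hom}_{\mathbb T_{\mathfrak n}}\big(L_p,\mathcal X_p(J^P)_{\mathfrak n}\big)$$
*is an isomorphism.*

*(b) For each $D\subset P$ of even cardinality there is a surjection of $\mathbb T_{\mathfrak n}[G_F]$-modules with finite kernel*
$$T_{\mathfrak n}J^\emptyset\otimes_{\mathbb T_{\mathfrak n}}\bigotimes_{p\in D}L_p\longrightarrow T_{\mathfrak n}J^D,$$
*where $G_F$ acts on the first factor only.*

*(c) Suppose that no prime of $P$ above $\ell$ is scalar. Then the map in (b) is an isomorphism for $D=P$. Moreover, for every $D\subset P$ of even cardinality,*
$$\dim J^D[\mathfrak n]=2^{k(D)}\dim J^\emptyset[\mathfrak n].$$

A prime $p\mid\ell$ can be scalar only if $\zeta_\ell\in F_p$, by (2.5) below. So for $F=\mathbb Q$ the hypothesis of (c) is automatic unless $\ell=2\in P$.

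**Corollary 2.** *In Helm's setting the following hold.*

1. *[He, Theorem 6.1] holds at every non-Eisenstein maximal ideal, for every $\Gamma_H(M)$. This proves Helm's conjecture.*
2. *Exclude the case in which $\ell=2$ divides $N$ and $2$ is scalar. Then [He, Corollary 8.10] holds with equality. In particular, $\dim J^D[\mathfrak n]=2$ if and only if $\dim J^\emptyset[\mathfrak n]=2$ and $\mathfrak n$ is controllable at every prime of $D$.*
3. *If $\ell\nmid 2NM$, then $\dim J^D[\mathfrak n]=2^{k(D)+1}$.*

The proof rests on the following form of Ihara's lemma.

**Theorem 3.** *Let $X_K$ be any Shimura curve over a totally real field, and let $\mathbb F$ be any finite field. Let $v$ be a prime at which the quaternion algebra splits and $K_v=\mathrm{GL}_2(\mathcal O_v)$. Let $\pi_1,\pi_2:X_{K_0(v)}\to X_K$ be the degeneracy maps. If $c_1,c_2\in H^1(X_K(\mathbb C),\mathbb F)$ satisfy $\pi_1^*c_1+\pi_2^*c_2=0$, then $c_1$ and $c_2$ pull back to zero on $X_{K'}$ for some open $K'\subset K$.*

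*In particular, $\pi_1^*+\pi_2^*$ is injective after localization at any non-Eisenstein maximal ideal.*

Theorem 1 does not treat Eisenstein ideals, and it does not give the exact multiplicity when a prime of $P$ above $\ell$ is scalar. For $F\ne\mathbb Q$, part (c) computes a ratio of multiplicities, whereas [Ma] gives an absolute value at minimal level.

### 1.4. Method

The classical proof of Ihara's lemma at $v$ uses the congruence subgroup property with $v$ inverted [Ih, R1]. For quaternion division algebras this is a conjecture of Serre. We show that a class violating the lemma at $v$ also violates it at almost every prime that splits in a certain number field. With all those primes inverted, the congruence subgroup property is a theorem of Prasad and Rapinchuk [PR].

The relation between supersingular points and $q$-arithmetic groups is Ihara's [Ih]. Passing to a definite algebra at an auxiliary prime is Ribet's idea [R2], and it was applied to Ihara's lemma in [MS].

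In §4 we compute exactly the effect of ramifying the quaternion algebra at one more prime. There we use two ideas from [He, §§6–7]: auxiliary primes with non-scalar Frobenius, and the use of an abstract isomorphism to prove that a natural map is onto.

## 2. Preliminaries

### 2.1. Conventions

Let $B=B_\Delta$ and $\hat B=B\otimes_F\mathbb A_{F,f}$. Let $\nu$ be the reduced norm and $B^1$ its kernel on $B^\times$. A *level* is a compact open subgroup $K=\prod K_v$ of $\hat B^\times$.

If $\Delta$ is definite, $X_K$ is the finite set $B^\times\backslash\hat B^\times/K$. If $\Delta$ is indefinite, $X_K$ is the smooth projective curve over $F$ with
$$X_K(\mathbb C)=B^\times\backslash\big((\mathbb C\setminus\mathbb R)\times\hat B^\times\big)/K,$$
with cusps added when $B=M_2(\mathbb Q)$. We normalize canonical models so that $\mathrm{Frob}_v$ acts on the set of geometric components $F_+^\times\backslash\mathbb A_{F,f}^\times/\nu(K)$ as a uniformizer $\varpi_v$. A double coset $KgK=\bigsqcup g_iK$ acts on points and on homology by $x\mapsto\sum xg_i$. It acts on $\operatorname{Pic}^0$ by the dual map.

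Call $K$ *small* if $K_a\subset 1+r^2M_2(\mathcal O_a)$ for some prime $a\notin\Delta$ of residue characteristic $r$. The prime $a$ is always taken different from the other primes under discussion. At small level there are no elliptic points, and in the definite case all stabilizers are central.

Let $p\notin\Delta$, and fix a small level $K^p$ away from $p$. We use three spaces:

- $X_{\mathrm s}$, attached to $B_\Delta$ with $K_p=\mathrm{GL}_2(\mathcal O_p)$;
- $X_{\mathrm I}$, attached to $B_\Delta$ with $K_p$ the standard Iwahori subgroup;
- $X_{\mathrm r}$, attached to $B_{\Delta\cup\{p\}}$ with $K_p$ maximal.

The element $w=w_p=\left(\begin{smallmatrix}0&1\\ \varpi_p&0\end{smallmatrix}\right)$ acts on $X_{\mathrm I}$. A uniformizer $\Pi$ of the local division algebra acts on $X_{\mathrm r}$. On homology we put $u=u_p=-w$ and $u=u_p=\Pi$ respectively. In both cases $u^2=S_p$.

Let $\pi_1:X_{\mathrm I}\to X_{\mathrm s}$ be the projection, and let $\pi_2=\pi_1\circ w$. Write $\pi_*=(\pi_{1*},\pi_{2*})$ for pushforward on homology and $\pi^*=\pi_1^*+\pi_2^*$ for transfer. Then
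$$\pi_*\pi^*=\begin{pmatrix}\mathrm Np+1&S_p^{-1}T_p\\ T_p&\mathrm Np+1\end{pmatrix}.\tag{2.1}$$

### 2.2. Hecke modules

Let $\bar\rho:G_F\to\mathrm{GL}_2(\mathbb F)$ be absolutely irreducible and totally odd, with $\mathbb F$ finite of characteristic $\ell$. Put $\mathcal O=W(\mathbb F)$, and let $\epsilon$ be the $\ell$-adic cyclotomic character. Let $\Sigma$ be a sufficiently large finite set of primes, and let $\mathfrak m\subset\mathcal O[T_v,S_v:v\notin\Sigma]$ be the maximal ideal attached to $\bar\rho$. Put
$$H(K)=H_1(X_K(\mathbb C),\mathcal O)_{\mathfrak m}\quad\text{or}\quad H(K)=\mathcal O[X_K]_{\mathfrak m},$$
according as $\Delta$ is indefinite or definite. By Chebotarev's theorem, enlarging $\Sigma$ does not change these modules. Functions factoring through $\nu$ are Eisenstein, and so is $H_0$ of a Shimura curve. They vanish on localization at $\mathfrak m$.

Let $R$ be the universal deformation ring of $\bar\rho$ unramified outside $\Sigma$, and let $V\cong R^2$ be the universal representation. By [C2, C3, Ta], $R$ surjects onto the algebra generated by the $T_v,S_v$ on any finite sum of the $H(K)$. This map sends $\operatorname{tr}\mathrm{Frob}_v$ to $T_v$ and $\det\mathrm{Frob}_v$ to $\mathrm Nv\,S_v$.

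For a curve, $H(K)\otimes\overline{\mathbb Q}_\ell$ is a direct sum of specializations of $V$. Hence $R[G_F]$ acts through its image in $\operatorname{End}_R(V)$. That image is everything, by Burnside's theorem and Nakayama's lemma. Morita equivalence gives
$$H(K)=V\otimes_RM(K),\qquad M(K):=\operatorname{Hom}_{R[G_F]}(V,H(K)),$$
and the $R[G_F]$-submodules of $H(K)$ are the $V\otimes_R M'$ with $M'\subset M(K)$. In the definite case put $M(K)=H(K)$.

In both cases $M(K)$ is a lattice in a space of weight two automorphic forms of level $K$. We write $H_{\mathrm s},H_{\mathrm I},H_{\mathrm r}$ and $M_{\mathrm s},M_{\mathrm I},M_{\mathrm r}$ for the modules attached to the three spaces of §2.1.

The intersection pairing, or the standard pairing on $\mathcal O[X_K]$, identifies the $\mathcal O$-dual of $H(K)$ with the corresponding module for $\bar\rho^\vee(1)$. Pushforward and transfer are adjoint.

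**Lemma 2.1.** *Let $K'\subset K$ be levels with $K'$ normal. The map from coinvariants $M(K')_K\to M(K)$ is surjective with finite kernel. It is bijective if $\Delta$ is definite, or if $\bar\rho(W_p)$ is scalar for some $p\in\Delta$.*

*Proof.* The definite case is clear. In the indefinite case, the group $G=K/K'(K\cap F^\times)$ acts generically freely on $X_{K'}$, with quotient $X_K$. Since $H_0(X_{K'})_{\mathfrak m}=0$, the Hochschild–Serre sequence identifies $H(K')_G$ with the localized equivariant homology $H_1^G(X_{K'},\mathcal O)_{\mathfrak m}$. There is a $G_F$-equivariant exact sequence
$$\bigoplus_x\mu_{e_x}\otimes\mathcal O\to H_1^G(X_{K'},\mathcal O)\to H_1(X_K,\mathcal O)\to0,$$
where $x$ runs over the geometric branch points in $X_K$ and $e_x$ is the ramification index. This proves the first assertion.

Suppose that $p\in\Delta$, so that there are no cusps, and that the kernel is nonzero. Then $\bar\rho$ is a constituent of the left-hand term. Each branch point is elliptic. It therefore has complex multiplication by a quadratic extension $E\subset B$ of $F$, and is defined over $E^{\mathrm{ab}}$. The field $E^{\mathrm{ab}}$ is Galois over $F$ and contains all roots of unity. Hence $\bar\rho(G_E)$ is abelian for one such $E$.

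Since $E$ embeds in $B$, the prime $p$ does not split in $E$, so $G_F=G_EW_p$. If $\bar\rho(W_p)$ were scalar, then $\bar\rho(G_F)$ would be abelian. This contradicts absolute irreducibility. ∎

### 2.3. Semistable reduction

We use the two standard descriptions of bad reduction, in the notation of §2.1. Both are compatible with Hecke operators and with changes of small level away from $p$.

**(G1)** (Deligne–Rapoport and Carayol; [DR, C1, Ja], see also [MS, §2].) Let $\Delta$ be indefinite. Then $X_{\mathrm s}$ has good reduction $\bar X_{\mathrm s}$ at $p$, and $X_{\mathrm I}$ has a regular semistable model. Its special fibre $\bar X_{\mathrm I}$ is the union of two copies of $\bar X_{\mathrm s}$, embedded by $j_1$ and $j_2=w^{-1}j_1$, where
$$\pi_1j_1=\pi_2j_2=1,\qquad\pi_2j_1=\mathrm{Fr},\qquad\pi_1j_2=S_p^{-1}\mathrm{Fr}.\tag{2.2}$$
The two copies cross at the supersingular points. These form the set $X_{\mathrm r}$, which maps onto the set of components of $\bar X_{\mathrm s}$ by the reduced norm. Both Frobenius and $w$ act on the crossing points as $\Pi$.

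**(G2)** (Čerednik and Drinfeld; [BC, Va], see also [R2, Ra].) Let $\Delta$ be definite. Then $X_{\mathrm r}$ has a semistable model whose geometric special fibre is a union of projective lines. The dual graph has edge set $X_{\mathrm I}$ and vertex set $X_{\mathrm s}\sqcup X_{\mathrm s}$. The edge $x$ runs from $\pi_1x$ in the first copy to $\pi_2x$ in the second. Both Frobenius and $\Pi$ act on oriented edges as $-w$.

Some sources, in the case $B\neq M_2(\mathbb Q)$, take the level smaller than we do. Our statements follow on dividing their models by a finite group, which acts freely. Indeed, smallness makes the action free on the generic fibres and on the finite sets above. An isolated fixed point in the smooth locus of a special fibre would lift to the generic fibre, by Weierstrass preparation.

Let $X$ be the semistable curve in either case, and let $C_1$ be the module of $1$-chains of its dual graph. We use the following facts from [SGA7, IX].

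- There is a specialization map $\mathrm{sp}:H_1(X,\mathcal O)\to C_1$ whose image is the module of cycles. This module is the character group of $\operatorname{Pic}^0X$ tensored with $\mathcal O$.
- The adjoint $\iota:C_1\to H_1(X,\mathcal O)$ has the coboundaries as kernel. Its image, the *toric part*, is saturated and isotropic. If all components are rational, it equals $\ker(\mathrm{sp})$.

These facts hold also for $p\mid\ell$. Both maps commute with Hecke operators, pushforward and transfer away from $p$. They also commute with $u$; in (G1) this uses the fact that $w$ reverses the orientation of the edges. For $g\in W_p$ we have
$$\mathrm{sp}(gx)=u^{\deg g}\,\mathrm{sp}(x),\qquad g\,\iota(y)=\epsilon(g)u^{\deg g}\,\iota(y).\tag{2.3}$$

In case (G1) the $0$-chains are Eisenstein. So $\mathrm{sp}:H_{\mathrm I}\to M_{\mathrm r}$ is surjective, and $\iota:M_{\mathrm r}\to H_{\mathrm I}$ is injective with saturated image. In case (G2) we obtain an exact sequence
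$$0\to M_{\mathrm s}^2\xrightarrow{\pi^*}M_{\mathrm I}\xrightarrow{\ \iota\ }V\otimes_R M_{\mathrm r}\xrightarrow{\mathrm{sp}}M_{\mathrm I}\xrightarrow{\pi_*}M_{\mathrm s}^2\to0.\tag{2.4}$$

By Jacquet–Langlands, $M_{\mathrm r}[1/\ell]$ is isomorphic to the $p$-new part of $M_{\mathrm I}[1/\ell]$, compatibly with Hecke operators away from $p$. On the part belonging to one automorphic representation, $u$ is a scalar on each side. The map $\mathrm{sp}$ shows that the two scalars agree. On these modules we have
$$\det(g\mid V)=\epsilon(g)u^{2\deg g},\qquad \operatorname{tr}(g\mid V)=(1+\epsilon(g))u^{\deg g}\qquad(g\in W_p).\tag{2.5}$$
The first formula expresses the central character. The second follows because, by (2.3), each $p$-new specialization of $V$ has $u^{\deg}$ as a quotient character. As $\epsilon|_{W_p}\ne1$, its largest quotient with this character has dimension exactly one.

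## 3. Ihara's lemma

We use the following special case of [PR, Theorem B]. The standing hypothesis of that paper, the Margulis–Platonov conjecture, is known for $B^1$ [PlR, Chapter 9].

**Theorem** (Prasad–Rapinchuk). *Let $S$ be a set of primes of $F$ at which $B$ splits. Suppose that $S$ contains all but finitely many of the primes that split completely in some finite Galois extension of $F$. Then every finite index subgroup of the group of $S$-integral points of $B^1$ contains a congruence subgroup.*

**Proof of Theorem 3.** After pulling back, we may assume that $K$ is small. The group $\mathrm{GL}_2(F_v)$ acts on
$$\varinjlim_{K_v'}H^1(X_{K^vK'_v},\mathbb F),$$
and in this limit $c_1=-w_vc_2$. So the image of $c_1$ is fixed by $K_v$ and by $w_vK_vw_v^{-1}$, hence by $\mathrm{SL}_2(F_v)$. The same then holds for $c_2$. Let $c$ be either class.

Let $S$ be the set of primes $q\ne v$ with the following properties:

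- $q$ is prime to the characteristic of $\mathbb F$;
- $B$ splits at $q$ and $K_q=\mathrm{GL}_2(\mathcal O_q)$;
- $\mathrm{Frob}_q$ acts trivially on $H^1(X_{K,\bar F},\mathbb F)$, and $S_q$ acts trivially on $X_K$.

By class field theory, $S$ satisfies the hypothesis of the Prasad–Rapinchuk theorem.

*Step 1: for $q\in S$, the degeneracy maps at $q$ satisfy $\pi_1^*c=\pi_2^*c$.*

Apply (G1) at $q$. By smooth and proper base change, we may regard $c$ as a class on the geometric special fibre $\bar X_{\mathrm s}$. It suffices to show that $d=\pi_1^*c-\pi_2^*c$ vanishes on $\bar X_{\mathrm I}$. By (2.2) and the definition of $S$,
$$j_1^*d=c-\mathrm{Fr}^*c=0,\qquad j_2^*d=(S_q^{-1}\mathrm{Fr})^*c-c=0.$$
Thus $d$ lies in $H^1$ of the dual graph. This is the space of functions $X_{\mathrm r}\to\mathbb F$ modulo those that factor through $\nu$. Let $f$ be a function representing $d$.

Now let the level at $v$ shrink. In the limit, the cohomology of the dual graphs is $\mathcal C/\mathcal C_0$. Here $\mathcal C$ is the union of the spaces of functions on the finite sets, and $\mathcal C_0$ is the subspace factoring through $\nu$. The quotient $\mathcal C/\mathcal C_0$ embeds $\mathrm{GL}_2(F_v)$-equivariantly in the limit of the groups $H^1(\bar X_{\mathrm I},\mathbb F)$.

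The degeneracy maps at $q$ commute with $\mathrm{GL}_2(F_v)$. Hence the class of $f$ in $\mathcal C/\mathcal C_0$ is fixed by $\mathrm{SL}_2(F_v)$. That group acts trivially on $\mathcal C_0$, so $h\mapsto hf-f$ is a homomorphism $\mathrm{SL}_2(F_v)\to\mathcal C_0$. It is zero because $\mathrm{SL}_2(F_v)$ is perfect.

So $f$ itself is $\mathrm{SL}_2(F_v)$-invariant. Strong approximation for the definite algebra $B_{\Delta\cup\{q\}}$, which splits at $v$, shows that $f$ factors through $\nu$. Therefore $d=0$, already at the original level.

*Step 2: $c$ extends to $S$-arithmetic groups.*

For $g\in\hat B^\times$ put $\Gamma(g)=B^1\cap gKg^{-1}$. Pulling $c$ back along the map $z\mapsto[z,g]$ on the upper half plane gives a homomorphism $c_g:\Gamma(g)\to\mathbb F$. Step 1 gives
$$c_g=c_{gw_q}\quad\text{on }\Gamma(g)\cap\Gamma(gw_q),\qquad\text{for all }g\in\hat B^\times,\ q\in S.\tag{3.1}$$

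Fix $g$. For $Q\subset S$, let $\Gamma_Q$ be the group of $\gamma\in B^1$ that lie in $g_rK_rg_r^{-1}$ for all primes $r\notin Q$. Suppose that $Q$ is finite. Since $B$ splits at $\tau$, strong approximation shows that $\Gamma_Q$ is dense in $\prod_{q\in Q}\mathrm{SL}_2(F_q)$. It therefore acts on the product of the Bruhat–Tits trees with a cube as strict fundamental domain. We may choose the cube so that its vertex stabilizers are the groups
$$\Gamma\Big(g\prod_{q\in Q'}w_q\Big),\qquad Q'\subset Q.$$

The product of trees is simply connected. So $\Gamma_Q$ is the colimit of the stabilizers of the faces of this cube [BH, II.12]. By (3.1), the homomorphisms attached to adjacent vertices agree on the stabilizer of the edge joining them. They therefore agree on the stabilizer of every face, and glue to a homomorphism $\Gamma_Q\to\mathbb F$.

These homomorphisms are compatible as $Q$ grows. Thus $c_g$ extends to $\Gamma_S=\bigcup_Q\Gamma_Q$. By the Prasad–Rapinchuk theorem, $c_g$ vanishes on a congruence subgroup of $\Gamma(g)$.

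*Step 3: conclusion.*

Let $g_1,\dots,g_h$ represent the components of $X_K(\mathbb C)$. Choose an open $U\subset K$ such that each $c_{g_i}$ vanishes on $B^1\cap g_iUg_i^{-1}$. Put $\mathcal E=\mathcal O_F^\times\cap U$.

By Chevalley's theorem [Ch], the finite index subgroup $\mathcal E^2\subset\mathcal O_F^\times$ is a congruence subgroup. So there is an open $K'\subset U$, normal in $K$, with $\nu(K')\cap F^\times\subset\mathcal E^2$. Then
$$B^\times\cap g_iK'g_i^{-1}\subset\mathcal E\cdot(B^1\cap g_iUg_i^{-1}).$$
Hence $c$ vanishes on the component of $X_{K'}(\mathbb C)$ given by $g_i$. The pullback of $c$ is $K$-invariant, and every component is a $K$-translate of one of these. So the pullback is zero.

Finally, $H(K')\to H(K)$ is surjective by Lemma 2.1. Dually, pullback is injective on every non-Eisenstein localization of $H^1(X_K,\mathbb F)$. This proves the last assertion. ∎

**Corollary 3.1.** *For any $\Delta$, any $p\notin\Delta$ and any small $K^p$, the map $\pi_*:M_{\mathrm I}\to M_{\mathrm s}^2$ is surjective. The map $\pi^*:M_{\mathrm s}^2\to M_{\mathrm I}$ is injective with torsion-free cokernel.*

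*Proof.* For curves, surjectivity follows from Theorem 3 by duality and Nakayama's lemma. In the definite case, functions with $\pi_1^*f_1+\pi_2^*f_2=0$ are $\mathrm{SL}_2(F_p)$-invariant. They therefore factor through $\nu$ and are Eisenstein, and surjectivity follows in the same way. The assertion about $\pi^*$ is dual to surjectivity for $\bar\rho^\vee(1)$. ∎

## 4. Ramifying the algebra at one prime

Keep $\Delta$, $p$ and the small level $K^p$. For an $R[u^{\pm1}]$-module $E$, put
$$\mathcal F_p(E)=(V\otimes_RE)\big/\big\langle\, gv\otimes e-v\otimes u^{\deg g}e\ :\ g\in W_p,\ v\in V,\ e\in E\,\big\rangle .$$
The functor $\mathcal F_p$ is right exact. We define an $R[u^{\pm1}]$-linear map
$$\theta:\mathcal F_p(M_{\mathrm I})\to M_{\mathrm r}.$$

If $\Delta$ is indefinite, $\theta$ is induced by $\mathrm{sp}:V\otimes_R M_{\mathrm I}\to M_{\mathrm r}$, using (2.3).

If $\Delta$ is definite, fix a perfect alternating form $\langle\ ,\ \rangle$ on $V$. For any $R[u^{\pm1}]$-module $N$, the map $x\mapsto\langle\,\cdot\,,x\rangle$ identifies $V\otimes_R N$ with $\operatorname{Hom}_R(V,N)$. We have $\langle gv,x\rangle=\det(g)\langle v,g^{-1}x\rangle$. So if (2.5) holds on $N$, then for $g\in W_p$
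$$gx=\epsilon(g)u^{\deg g}x\iff\langle gv,x\rangle=u^{\deg g}\langle v,x\rangle\ \text{ for all }v\in V.\tag{4.1}$$
By (2.3) and (4.1), the formula $\theta(v\otimes y)=\langle v,\iota(y)\rangle$ defines the required map.

In both cases $\theta$ commutes with Hecke operators, pushforward and transfer away from $p$.

**Theorem 4.1.** *The map $\theta:\mathcal F_p(M_{\mathrm I})\to M_{\mathrm r}$ is surjective. It is bijective if $p\nmid\ell$.*

### 4.1. Proof when $\Delta$ is indefinite

Surjectivity was noted in §2.3. Assume $p\nmid\ell$.

The model in (G1) is regular. By the Picard–Lefschetz formula, an inertia element $\sigma$ therefore acts on $H_{\mathrm I}$ by
$$\sigma-1=\pm t_\ell(\sigma)\,\iota\circ\mathrm{sp},$$
where $t_\ell$ is the tame character onto $\mathbb Z_\ell$. Since $\mathrm{sp}$ is onto, the inertia coinvariants are $H_{\mathrm I}/\iota(M_{\mathrm r})$. This is the localized étale homology $\bar H$ of the geometric special fibre. It lies in an exact sequence
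$$0\to H_{\mathrm s}^2\xrightarrow{\ j\ }\bar H\xrightarrow{\mathrm{sp}}M_{\mathrm r}\to0,\qquad j=j_{1*}+j_{2*}.$$

Let $\phi$ denote Frobenius, which acts on homology as $\mathrm{Fr}_*$. Then $\mathcal F_p(M_{\mathrm I})$ is the cokernel of $1-u^{-1}\phi=1+w^{-1}\phi$ on $\bar H$. We claim that
$$1+w^{-1}\phi=j\circ\pi_*\quad\text{on }\bar H.\tag{4.2}$$

Use (2.2) together with $w^{-1}j_1=j_2$ and $w^{-1}j_2=j_1S_p^{-1}$. Composed with $j_{1*}$, both sides of (4.2) give $j_{1*}+j_{2*}\phi$. Composed with $j_{2*}$, both give $j_{2*}+j_{1*}S_p^{-1}\phi$. Both sides also take values in $\ker(\mathrm{sp})$.

Their difference thus induces a $\phi$-equivariant map $M_{\mathrm r}\to H_{\mathrm s}^2$. The eigenvalues of $\phi$ are roots of unity on the source, and have absolute value $\sqrt{\mathrm Np}$ on the target. The target is torsion-free, so the map is zero. This proves (4.2).

By Corollary 3.1, $\pi_*$ is onto. So the image of $1+w^{-1}\phi$ is $j(H_{\mathrm s}^2)=\ker(\mathrm{sp})$, and $\theta$ is bijective. ∎

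### 4.2. Primes with non-scalar Frobenius

In this subsection the subscripts $\mathrm s,\mathrm I,\mathrm r$ and the operator $u$ refer to a prime $q\notin\Delta$, and $\Delta$ is arbitrary. Put
$$M_{\mathrm{sub}}=\ker(\pi_*:M_{\mathrm I}\to M_{\mathrm s}^2),\qquad M_{\mathrm{quo}}=\operatorname{coker}(\pi^*:M_{\mathrm s}^2\to M_{\mathrm I}).$$
By Corollary 3.1, both are lattices in the $q$-new part of $M_{\mathrm I}[1/\ell]$. They have the same rank as $M_{\mathrm r}$.

**Lemma 4.2.** *Suppose that $q\nmid\ell$, and that $\bar\rho(\phi)$ is not scalar for some $\phi\in W_q$ of degree one. Then there are $R$-linear isomorphisms $M_{\mathrm{sub}}\cong M_{\mathrm r}\cong M_{\mathrm{quo}}$ that commute with the Hecke operators away from $q$.*

*Proof.* As $\bar\rho(\phi)$ is not scalar, $V$ has a basis $e,\phi e$. Let $E$ be any of the three modules. By (2.5), this basis identifies $V\otimes_R E$ with
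$$E[t]\big/(t-u)(t-\mathrm Nq\,u)E[t],$$
with $\phi$ acting as $t$. The kernel $E^+$ of $\phi-\mathrm Nq\,u$ is $(t-u)E\cong E$. The cokernel $E^-$ of $\phi-u$ is also isomorphic to $E$.

Suppose that $\Delta$ is definite. By (2.3) and (2.4), $\iota$ embeds $M_{\mathrm{quo}}$ in $M_{\mathrm r}^+$ with saturated image, and $\mathrm{sp}$ maps $M_{\mathrm r}^-$ onto $M_{\mathrm{sub}}$.

Suppose that $\Delta$ is indefinite. The module $M_{\mathrm r}$ is torsion-free and $q$-new. So $\iota$ lands in $V\otimes_R M_{\mathrm{sub}}$, and $\mathrm{sp}$ factors through $V\otimes_R M_{\mathrm{quo}}$. By (2.3), $\iota$ embeds $M_{\mathrm r}$ in $M_{\mathrm{sub}}^+$ with saturated image, and $\mathrm{sp}$ maps $M_{\mathrm{quo}}^-$ onto $M_{\mathrm r}$.

Each of these four maps is a saturated injection or a surjection between lattices of equal rank. So each is bijective. ∎

### 4.3. Proof when $\Delta$ is definite

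*Step 1: an auxiliary prime.* Choose a prime $q\notin\Sigma$ such that $\bar\rho(\mathrm{Frob}_q)$ is non-scalar of trace zero and $\mathrm Nq\equiv-1\pmod\ell$.

For odd $\ell$, apply Chebotarev's theorem to a complex conjugation. For $\ell=2$, the image of $\bar\rho$ has even order, since a group of odd order has no absolutely irreducible representation of dimension two. An element of order two is non-scalar and unipotent, so it has trace zero. The congruence on $\mathrm Nq$ is automatic in this case.

Add $q$ to $\Sigma$. Write $M(\alpha,\beta)$ for the module of type $\alpha\in\{\mathrm s,\mathrm I,\mathrm r\}$ at $p$ and type $\beta\in\{\mathrm s,\mathrm I,\mathrm r,\mathrm{sub},\mathrm{quo}\}$ at $q$. The letter $u$ again means $u_p$. Since $\theta$ commutes with the degeneracy maps at $q$, we obtain maps
$$\theta_\beta:\mathcal F_p(M(\mathrm I,\beta))\to M(\mathrm r,\beta),\qquad\beta\in\{\mathrm s,\mathrm I,\mathrm{sub},\mathrm{quo}\}.$$
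The theorem concerns $\theta_{\mathrm s}$. In Steps 2 and 3, $\star$ denotes either $\mathrm{sub}$ or $\mathrm{quo}$.

*Step 2: the sequence (2.4) stays exact for the modules $M(\,\cdot\,,\star)$.* Let $C_{\mathrm s}$ and $C_{\mathrm I}$ be the exact complexes (2.4) at $p$, with spherical and Iwahori level at $q$. By Corollary 3.1 at $q$, the map $\pi_*:C_{\mathrm I}\to C_{\mathrm s}^2$ is termwise surjective. Likewise $\pi^*:C_{\mathrm s}^2\to C_{\mathrm I}$ is termwise injective with torsion-free cokernels. So the kernel of the first map and the cokernel of the second are exact complexes of torsion-free modules.

It follows that
$$\iota(M(\mathrm I,\star))=\{x\in V\otimes_R M(\mathrm r,\star):gx=\epsilon(g)u^{\deg g}x\ \text{ for all }g\in W_p\}.\tag{4.3}$$
The inclusion $\subset$ is (2.3). Conversely, for $x$ on the right, (2.3) gives $(\epsilon(g)-1)\,\mathrm{sp}(x)=0$ for all $g\in W_p$. Hence $\mathrm{sp}(x)=0$, and $x$ lies in the image of $\iota$.

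*Step 3: $\theta_\star$ is surjective, and bijective if $p\nmid\ell$.* Lemma 4.2 gives $R[u^{\pm1}]$-linear isomorphisms
$$M(\mathrm I,\star)\cong M(\mathrm I,\mathrm r),\qquad M(\mathrm r,\star)\cong M(\mathrm r,\mathrm r).$$
The set $\Delta\cup\{q\}$ is indefinite, so §4.1 applies to it. We obtain an $R[u^{\pm1}]$-linear surjection
$$\theta':\mathcal F_p(M(\mathrm I,\star))\to M(\mathrm r,\star),$$
which is bijective if $p\nmid\ell$. It need not equal $\theta_\star$.

Let $y\in M(\mathrm I,\star)$. The map $h(v)=\theta'(v\otimes y)$ satisfies $h(gv)=u^{\deg g}h(v)$ for $g\in W_p$. By (4.1) and (4.3), there is $y'\in M(\mathrm I,\star)$ with
$$h(v)=\langle v,\iota(y')\rangle=\theta_\star(v\otimes y')\qquad\text{for all }v.$$
So the image of $\theta_\star$ contains the image of $\theta'$, and $\theta_\star$ is onto. If $p\nmid\ell$, then $\theta_\star$ is a surjection between isomorphic finitely generated $\mathcal O$-modules, and is therefore bijective.

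*Step 4: removing $q$.* Let $A$ be the matrix (2.1) at $q$. On modules spherical at $q$, its entries are given by elements of $R$. By the choice of $q$, these lie in the maximal ideal of $R$.

Put $\Omega(E)=E^2/AE^2$. This functor is right exact and commutes with $\mathcal F_p$. For finitely generated $E$, Nakayama's lemma shows that $\Omega(E)=0$ implies $E=0$.

Since $\pi_*$ is onto and $\pi_*\pi^*=A$, there are exact sequences
$$M(\alpha,\mathrm{sub})\to M(\alpha,\mathrm{quo})\to\Omega(M(\alpha,\mathrm s))\to0 .$$
They give a commutative diagram with exact rows:
$$\begin{array}{ccccccc}
\mathcal F_pM(\mathrm I,\mathrm{sub})&\to&\mathcal F_pM(\mathrm I,\mathrm{quo})&\to&\Omega(\mathcal F_pM(\mathrm I,\mathrm s))&\to&0\\
\downarrow{\scriptstyle\theta_{\mathrm{sub}}}&&\downarrow{\scriptstyle\theta_{\mathrm{quo}}}&&\downarrow{\scriptstyle\Omega(\theta_{\mathrm s})}\\
M(\mathrm r,\mathrm{sub})&\to&M(\mathrm r,\mathrm{quo})&\to&\Omega(M(\mathrm r,\mathrm s))&\to&0.
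\end{array}$$
By Step 3, $\Omega(\theta_{\mathrm s})$ is onto. Hence $\Omega(\operatorname{coker}\theta_{\mathrm s})=0$, and $\theta_{\mathrm s}$ is onto.

Suppose that $p\nmid\ell$. Then $\Omega(\theta_{\mathrm s})$ is bijective. The matrix $A$ is injective on $M(\mathrm r,\mathrm s)^2$, because $\pi^*$ is injective and its $q$-old image meets the $q$-new module $\ker\pi_*$ trivially. By the snake lemma, $\Omega(\ker\theta_{\mathrm s})$ injects into $\ker\Omega(\theta_{\mathrm s})=0$. So $\ker\theta_{\mathrm s}=0$. This completes the proof of Theorem 4.1. ∎

**Corollary 4.3.** *Let $X_K$ be a Shimura curve of any level. Suppose that its quaternion algebra ramifies at $p$ and that $K_p$ is maximal. Then $H(K)$ is spanned by the $G_F$-translates of its toric part at $p$.*

*Proof.* Suppose first that $K$ is small. The span is an $R[G_F]$-submodule, so it equals $V\otimes_R M'$ for some $M'\subset M_{\mathrm r}$. Then $M'$ contains every $\langle v,\iota(y)\rangle$, and Theorem 4.1 gives $M'=M_{\mathrm r}$.

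In general, choose a small normal $K'\subset K$ with $K'_p=K_p$. The map $H(K')\to H(K)$ is onto by Lemma 2.1. It comes from a homomorphism of Jacobians, so it respects toric parts. ∎

## 5. Proof of Theorem 1

Take $\mathbb F=\mathbb T/\mathfrak n$, so that $\mathbb T_{\mathfrak n}$ is an $R$-algebra and $V_{\mathfrak n}=V\otimes_R\mathbb T_{\mathfrak n}$. On $\mathbb T_{\mathfrak n}$-modules we have $\mathcal F_p=L_p\otimes_{\mathbb T_{\mathfrak n}}(-)$.

By the end of §2.3, $L_p[1/\ell]$ is free of rank one over $\mathbb T_{\mathfrak n}[1/\ell]$. So $L_p/\mathfrak nL_p$ is nonzero. It is the largest quotient of $\bar\rho$ on which $W_p$ acts by $u_p^{\deg}$. Therefore
$$\dim L_p/\mathfrak nL_p=\begin{cases}2&\text{if $p$ is scalar,}\\ 1&\text{otherwise.}\end{cases}\tag{5.1}$$

**Proof of (a).** Let $H$ be the module $H(K)$ of the curve $X^P$, and let $H^t$ be its toric part at $p$. Then $T_{\mathfrak n}J^P$ is the direct summand $H_{\mathfrak n}$ of $H$, and $\mathcal X_p(J^P)_{\mathfrak n}=H_{\mathfrak n}/H^t_{\mathfrak n}$. The map in (a) is composition with the projection to this quotient.

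Write $H_{\mathfrak n}=V_{\mathfrak n}\otimes N$, so that $N$ is the source of the map. After inverting $\ell$, the quotient $H_{\mathfrak n}/H_{\mathfrak n}^t$ becomes $L_p\otimes N[1/\ell]$. Since $L_p[1/\ell]$ is free of rank one, the map in (a) becomes bijective. As $N$ is torsion-free, the map is injective. Moreover, every element of its target comes from a $\mathbb T_{\mathfrak n}[G_F]$-linear map $\varphi:V_{\mathfrak n}\to H_{\mathfrak n}[1/\ell]$ with
$$\varphi(V_{\mathfrak n})\subset H+H^t[1/\ell].$$

Let $H'$ be the module attached to $\bar\rho^\vee(1)$, which is the $\mathcal O$-dual of $H$. The toric parts of $H$ and $H'$ are orthogonal. So $\varphi(V_{\mathfrak n})$ pairs integrally with the toric part of $H'$. Being $G_F$-stable, it pairs integrally with all Galois translates of that toric part. These span $H'$, by Corollary 4.3. Hence $\varphi(V_{\mathfrak n})\subset H$, which proves surjectivity.

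**Proof of (b).** Choose a small normal subgroup of $K^P$ by shrinking $K_a$ at one prime $a$. We take $a$ away from the supports of a finite set of operators generating $\mathbb T$.

For $D\subset P$ of *either* parity, take the module $M$ for $B_{\Delta_0\cup D}$ with this small level outside $P$, maximal level at $D$, and Iwahori level at $P\setminus D$. Let $\tilde M_D$ be its module of $K_a$-coinvariants. The functor $\mathcal F_p$ commutes with coinvariants. So for $p\in P\setminus D$, Theorem 4.1 gives Hecke-equivariant surjections
$$\mathcal F_p(\tilde M_D)\to\tilde M_{D\cup\{p\}},\qquad\text{bijective if }p\nmid\ell.\tag{5.2}$$

Let $\bar M_D$ be the largest torsion-free quotient of $\tilde M_D$ that is new at all primes of $P$. By Jacquet–Langlands, the $\bar M_D[1/\ell]$ are isomorphic $\mathbb T$-modules. Put $N_D=(\bar M_D)_{\mathfrak n}$. For $|D|$ even, the contravariant Tate module of $J^D$ is the largest torsion-free $P$-new quotient of $H_1(X^D,\mathbb Z_\ell)$. So Lemma 2.1 gives
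$$T_{\mathfrak n}J^D=V_{\mathfrak n}\otimes N_D,\qquad\dim J^D[\mathfrak n]=2\mu(D),\quad\text{where }\mu(D):=\dim N_D/\mathfrak nN_D.\tag{5.3}$$

The kernel of $\tilde M_D\to\bar M_D$ contains no $P$-new eigensystem after inverting $\ell$. Hence (5.2) induces surjections $\mathcal F_p(\bar M_D)\to\bar M_{D\cup\{p\}}$. Localizing at $\mathfrak n$ gives surjections
$$L_p\otimes N_D\to N_{D\cup\{p\}}.\tag{5.4}$$
Both sides have the same rank, so the kernels are finite. Composing these maps and tensoring with $V_{\mathfrak n}$ proves (b).

**Proof of (c).** If $p$ is not scalar, then $L_p$ is cyclic by (5.1). We then have surjections
$$N_D\to L_p\otimes N_D\to N_{D\cup\{p\}}.$$
The outer terms are lattices of equal rank. So *(5.4) is bijective whenever $p$ is not scalar*, including when $p\mid\ell$.

We claim that the composite map
$$N_\emptyset\otimes\bigotimes_{p\in P}L_p\longrightarrow N_P\tag{5.5}$$
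is bijective. Here the set $P_\ell$ of primes of $P$ above $\ell$ is adjoined first.

If $P$ contains no scalar prime, the claim follows from what we have just shown. Suppose that $P$ contains a scalar prime. By Lemma 2.1, $\tilde M_P$ is then torsion-free, so $\tilde M_P=\bar M_P$. Let $\mathcal F$ be the composite of the functors $\mathcal F_p$ for $p\in P\setminus P_\ell$. By (5.2), the map $\mathcal F(\tilde M_{P_\ell})\to\tilde M_P$ is bijective. It factors into surjections
$$\mathcal F(\tilde M_{P_\ell})\to\mathcal F(\bar M_{P_\ell})\to\bar M_P,$$
so both of these are bijective. Localizing at $\mathfrak n$ gives
$$N_{P_\ell}\otimes\bigotimes_{p\in P\setminus P_\ell}L_p\cong N_P.$$
By hypothesis the primes of $P_\ell$ are not scalar, so $N_\emptyset\otimes\bigotimes_{p\in P_\ell}L_p\cong N_{P_\ell}$. This proves the claim, and with it the first assertion of (c).

Reducing (5.5) modulo $\mathfrak n$ and using (5.1) gives $\mu(P)=2^{k(P)}\mu(\emptyset)$. For any $D\subset P$, the surjections (5.4) give
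$$\mu(P)\le2^{k(P\setminus D)}\mu(D)\le2^{k(P)}\mu(\emptyset).$$
The outer terms are equal. Hence $\mu(D)=2^{k(D)}\mu(\emptyset)$, and (5.3) completes the proof. ∎

**Proof of Corollary 2.** Helm's variety $J^{\min}$ satisfies $T_{\mathfrak n}J^{\min}\cong V_{\mathfrak n}$. By [He, Corollary 4.10], his module $[J]_{\mathfrak n}$ is $\operatorname{Hom}_{\mathbb T_{\mathfrak n}[G_{\mathbb Q}]}(V_{\mathfrak n},T_{\mathfrak n}J)$. The module $\mathcal X_p(J^{\min})_{\mathfrak n}$ is the rank one torsion-free quotient of $V_{\mathfrak n}$ on which $W_p$ acts by $u_p^{\deg}$. It is therefore $L_p$ modulo torsion.

So the completion at $\mathfrak n$ of [He, Theorem 6.1] is Theorem 1(a), where $P$ is the set of primes dividing the discriminant and the rest of the level is absorbed into $K^P$. This proves (1). Part (2) is Theorem 1(c).

If $\ell\nmid2NM$, the $\mathfrak n$-torsion of the modular Jacobian has dimension two [Wi, Theorem 2.1]. Hence $\dim J^\emptyset[\mathfrak n]=2$, and (3) follows from (2). ∎

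## References

[BC] J.-F. Boutot and H. Carayol, *Uniformisation $p$-adique des courbes de Shimura: les théorèmes de Čerednik et de Drinfeld*, Astérisque 196–197 (1991).

[BH] M. Bridson and A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.

[C1] H. Carayol, *Sur la mauvaise réduction des courbes de Shimura*, Compositio Math. 59 (1986).

[C2] H. Carayol, *Sur les représentations $\ell$-adiques associées aux formes modulaires de Hilbert*, Ann. Sci. École Norm. Sup. 19 (1986).

[C3] H. Carayol, *Formes modulaires et représentations galoisiennes à valeurs dans un anneau local complet*, Contemp. Math. 165 (1994).

[Ch] C. Chevalley, *Deux théorèmes d'arithmétique*, J. Math. Soc. Japan 3 (1951).

[DR] P. Deligne and M. Rapoport, *Les schémas de modules de courbes elliptiques*, Lecture Notes in Math. 349, 1973.

[DT] F. Diamond and R. Taylor, *Non-optimal levels of mod $l$ modular representations*, Invent. Math. 115 (1994).

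[Ha] M. M. Hamidi, *On the comparison of the D-new modular degree and the Shimura degree of modular abelian varieties*, arXiv:2607.23244.

[He] D. Helm, *On maps between modular Jacobians and Jacobians of Shimura curves*, Israel J. Math. 160 (2007); arXiv:math/0401265.

[Ih] Y. Ihara, *On modular curves over finite fields*, in Discrete Subgroups of Lie Groups and Applications to Moduli, Oxford Univ. Press, 1975.

[Ja] F. Jarvis, *Mazur's principle for totally real fields of odd degree*, Compositio Math. 116 (1999).

[Ma] J. Manning, *Patching and multiplicity $2^k$ for Shimura curves*, Algebra Number Theory 15 (2021); arXiv:1902.06878.

[MS] J. Manning and J. Shotton, *Ihara's lemma for Shimura curves over totally real fields via patching*, Math. Ann. 379 (2021); arXiv:1907.06043.

[PlR] V. Platonov and A. Rapinchuk, *Algebraic Groups and Number Theory*, Academic Press, 1994.

[PR] G. Prasad and A. Rapinchuk, *On the congruence kernel for simple algebraic groups*, Proc. Steklov Inst. Math. 292 (2016); arXiv:1503.03713.

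[Ra] A. Rajaei, *On the levels of mod $\ell$ Hilbert modular forms*, J. Reine Angew. Math. 537 (2001).

[R1] K. Ribet, *Congruence relations between modular forms*, Proc. ICM Warsaw 1983.

[R2] K. Ribet, *On modular representations of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ arising from modular forms*, Invent. Math. 100 (1990).

[R3] K. Ribet, *Multiplicities of Galois representations in Jacobians of Shimura curves*, Israel Math. Conf. Proc. 3 (1990).

[SGA7] A. Grothendieck et al., *Groupes de monodromie en géométrie algébrique I*, Lecture Notes in Math. 288, 1972.

[Ta] R. Taylor, *On Galois representations associated to Hilbert modular forms*, Invent. Math. 98 (1989).

[Va] Y. Varshavsky, *$p$-adic uniformization of unitary Shimura varieties II*, J. Differential Geom. 49 (1998).

[Wi] A. Wiles, *Modular elliptic curves and Fermat's Last Theorem*, Ann. of Math. 141 (1995).
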